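\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\R}{\mathbb R}

\begin{document}
\title[Intersections with nonlinear Cantor sets]{Intersections of self-similar sets with continued fraction and other nonlinear Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Furstenberg's intersection conjecture for base $b$ expansions and continued fractions with bounded partial quotients. More generally, let $X$ be a self-similar set and $Y$ an analytic self-conformal set with distinct limit geometries, both satisfying the open set condition. Then the intersection of $X$ with any $C^1$ diffeomorphic image of $Y$ has Assouad dimension at most $\max\{0,\dim_HX+\dim_HY-1\}$. No Diophantine condition is needed.
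\end{abstract}

\maketitle

\section{Introduction}

Furstenberg \cite{Fu70} conjectured that if $A_1$ and $A_2$ are closed subsets of the circle, invariant under multiplication by two multiplicatively independent integers respectively, then
\begin{equation}\label{furst}
\dim_H\big(A_1\cap h(A_2)\big)\le\max\{0,\dim_HA_1+\dim_HA_2-1\}
\end{equation}
for every invertible affine map $h$. This was proved by Shmerkin \cite{Sh19} and Wu \cite{Wu19}, and again by Austin \cite{Au22}. Slicing theorems of the same kind are now known for Bedford--McMullen carpets \cite{Al20} and in higher dimensions \cite{CS24}. Very recently Shmerkin and Usuki \cite{SU26} treated non-homogeneous self-similar systems under Diophantine hypotheses. All of these results concern sets generated by affine maps.

It is natural to ask for \eqref{furst} when one of the two sets is generated by nonlinear maps. The basic case is that of continued fractions against expansions in an integer base. The corresponding statement for sums of Cantor sets is due to Moreira \cite{Mo23} and Hochman--Shmerkin \cite{HS12}, and the continued fractions of typical points of missing-digit sets were studied in \cite{EFS11}. However, \eqref{furst} concerns every fibre of a projection rather than a typical one. To our knowledge it has remained open in the nonlinear case, even for the middle-third Cantor set and the set of numbers with partial quotients $1$ and $2$. The proofs of Furstenberg's conjecture use a convolution structure or the equidistribution of slopes under a rotation, and neither is available here.

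In this note we prove \eqref{furst} for such pairs of sets.

\vspace{0.2cm}

A \textit{regular system} is a finite family $\{g_j\}$ of real analytic maps of $[0,1]$ into itself, with $0<|g_j'|<1$, which satisfies the open set condition with an open subset of $[0,1]$. It is \textit{linear} if all its maps are affine. Up to an affine change of coordinates, every self-similar subset of $\R$ with the open set condition is the attractor of a linear regular system.

For a word $v=j_1\cdots j_n$, write $g_v=g_{j_1}\circ\cdots\circ g_{j_n}$ and $N_v=g_v''/g_v'$. For a left-infinite word $\omega=\cdots j_{-1}j_0$, the limit
$$
N_\omega=\lim_{n\to\infty}N_{j_{-n}\cdots j_0}
$$
exists and is analytic, see Subsection \ref{sec22}. We call the system \textit{strongly nonlinear} if distinct left-infinite words give distinct functions $N_\omega$. These functions describe the limit geometries of Sullivan \cite{Su88}, see also \cite{MY01}. The condition is strong separation for the dual system of B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT25}.

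We write $\dim_H$, $\dim_P$ and $\dim_A$ for the Hausdorff, packing and Assouad dimensions. For bounded sets $\dim_A$ dominates the other two and the upper box dimension, see \cite{Fr21}.

\begin{theorem}\label{th1}
Let $X$ be the attractor of a linear regular system and $Y$ the attractor of a strongly nonlinear regular system. For every $C^1$ diffeomorphism $h$ of $\R$,
$$
\dim_A\big(X\cap h(Y)\big)\le\max\{0,\dim_HX+\dim_HY-1\}.
$$
\end{theorem}

By Marstrand's slicing theorem \cite{Ma54}, the bound is attained by many affine maps $h$. The contraction ratios of $X$ are arbitrary. It would not be enough to assume that the system of $Y$ is not conjugate to a linear one, since it could still contain the system of $X$.

\vspace{0.2cm}

Continued fraction systems are strongly nonlinear, which leads to our second result. For an integer $b\ge2$, let $T_b(x)=bx\bmod1$, and let $T_G(x)=1/x\bmod 1$ be the Gauss map.

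\begin{theorem}\label{th2}
Let $A_1\subseteq[0,1)$ be closed in $\R/\mathbb Z$ with $T_bA_1\subseteq A_1$. Let $A_2\subseteq(0,1)\setminus\mathbb Q$ be compact with $T_GA_2\subseteq A_2$. For every $C^1$ diffeomorphism $h$ of $\R$,
$$
\dim_A\big(A_1\cap h(A_2)\big)\le\max\{0,\dim_HA_1+\dim_HA_2-1\}.
$$
\end{theorem}

For example, let $X$ be the middle-third Cantor set and $\mathrm{CF}_N$ the set of irrationals in $(0,1)$ with all partial quotients at most $N$. Kleinbock and Weiss \cite{KW05} showed that $\dim_H(X\cap \mathrm{CF}_N)\to\dim_HX$ as $N\to\infty$. Theorem \ref{th2} and the estimates of $\dim_H\mathrm{CF}_N$ in \cite{He92,JP18} give
$$
\dim_A(X\cap \mathrm{CF}_2)<0.163,\qquad
\dim_A(X\cap \mathrm{CF}_N)\le\frac{\log2}{\log3}-\frac{6}{\pi^2N}+O\Big(\frac{\log N}{N^2}\Big).
$$
The theorem also shows that the two expansions of a number are rarely both simple.

\begin{corollary}\label{c1}
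For $t\ge0$, the set of badly approximable $x\in(0,1)$ with
$$
\dim_H\overline{\{T_b^nx:n\ge0\}}+\dim_H\overline{\{T_G^nx:n\ge0\}}\le1+t
$$
has packing dimension at most $t$.
\end{corollary}

We do not treat unbounded partial quotients, or intersections of two nonlinear sets.

\vspace{0.2cm}

Our setup resembles the way Qiu, Wang and Wang \cite{QWW24} compute the Assouad dimension of graph-directed carpets. They maximize a count of cylinders over all fibres and all vertices of the graph, and observe that the count is submultiplicative. They then identify its growth rate through fibre entropy, which they compare with the entropy of the projection by the relative variational principle \cite{LW77}. We use a similar count, with the finite vertex set replaced by a compact family of nonlinear projections. The largest fibres give a stationary process, constructed as in \cite{Fu70}. The task is then to show that if the fibre entropy is positive, the projection of this process cannot be thin at most scales.

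Consecutive blocks of a stationary process need not be independent, but their mutual information is sublinear in their length. The main new step, Lemma \ref{sum}, shows that this is enough. It takes the place of the Balog--Szemer\'edi--Gowers theorem (see \cite{Ta10} for an entropy version) and of the inverse theorems of Hochman \cite{Ho14} and Shmerkin \cite{Sh19}. Lemma \ref{thin} is a form of the uniform entropy dimension of \cite{Ho14}. The linearization in Section \ref{sec5} follows ideas of \cite{BHR19}, and the passage to polynomials of bounded degree follows Rapaport \cite{Ra24}.

Section \ref{sec2} sets up the family of projections and the growth rate $\alpha$ of their fibres. Section \ref{sec3} constructs and studies the stationary process. Section \ref{sec4} contains the lemma on sums. The results stated above are proved in Section \ref{sec5}.

\section{Preliminary}\label{sec2}

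Let $X,Y$ be as in Theorem \ref{th1}, generated by $\{f_i\}$ and $\{g_j\}$, and put $s=\dim_HX+\dim_HY$.

\subsection{Notations and background}

From now on logarithms are to base $2$. For $t\in\mathbb Z$, put $[x]_t=2^{-t}\lfloor2^tx\rfloor$, coordinatewise if $x$ is a vector. Dyadic intervals and squares of \textit{level} $t$ are half-open and have side $2^{-t}$. We write $\mathcal N_k(E)$ for the number of dyadic squares of level $k$ that meet $E$.

We use two standard consequences of bounded distortion and the open set condition, see \cite{Fa97}. They hold for both systems. Consider the words $v$ with $|g_v([0,1])|\asymp2^{-k}$.
\begin{enumerate}
\item[(S1)] An interval of length $O(2^{-k})$ meets $g_v([0,1])$ for only $O(1)$ of these words.
\item[(S2)] There are $O(2^{k\dim_HY})$ of these words, and each has length $O(k)$.
\end{enumerate}

Shannon entropy and mutual information are denoted by $H$ and $I$. A random variable \textit{takes at most $N$ values given} a $\sigma$-algebra $\cC$ if it lies in a $\cC$-measurable set with at most $N$ elements. The following facts are consequences of the chain rule.
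\begin{enumerate}
\item[(E1)] If $W$ takes at most $N$ values given $\cC$, then $H(S|\cC,W)\ge H(S|\cC)-\log N$.
\item[(E2)] If $W$ is determined by $\cC$ and $S$, or by $\cC$ and $T$, then $I(S;T|\cC,W)\le I(S;T|\cC)$.
\item[(E3)] If $T_0,\dots,T_M$ are conditionally independent given $\cC$ and $S$, then $I(S;T_0,\dots,T_M|\cC)\le\sum_iI(S;T_i|\cC)$.
\end{enumerate}

\subsection{Limit geometries}\label{sec22}

Let $\Omega\subseteq\mathbb C$ be the $\eta$-neighbourhood of $[0,1]$, where $\eta$ is so small that each $g_j$ is holomorphic with $0<|g_j'|<1$ on $\overline\Omega$. Then $g_j(\Omega)\subseteq\Omega$. For finite words $\omega$ and $v$, the chain rule gives
\begin{equation}\label{chain}
N_{\omega v}=(N_\omega\circ g_v)\,g_v'+N_v.
\end{equation}
Let $\mathcal W$ be the compact space of finite and left-infinite words, two words being close if they share a long suffix. Since $g_v'$ decays exponentially in the length of $v$, the function $N_\omega$ is defined on $\Omega$ for all $\omega\in\mathcal W$. It is uniformly bounded, depends continuously on $\omega$, and satisfies \eqref{chain}.

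Define $G_\omega$ on $\Omega$ by $G_\omega(0)=0$, $G_\omega'(0)=1$ and $G_\omega''=N_\omega G_\omega'$. Then $|G_\omega'|\asymp1$, and $G_\emptyset$ is the identity. By \eqref{chain},
\begin{equation}\label{geom}
G_\omega\circ g_v=G_\omega(g_v(0))+d(\omega,v)\,G_{\omega v},\qquad d(\omega,v):=(G_\omega\circ g_v)'(0).
\end{equation}
We have $d(\omega,vv')=d(\omega,v)d(\omega v,v')$ and $|d(\omega,v)|\asymp|g_v([0,1])|$.

Strong nonlinearity is used only through the next lemma.

\begin{lemma}\label{past}
For every $C\ge1$ there is an integer $R$ such that the following holds for all large $k$. Let $\Psi=a+\kappa G_\omega$ and $\tilde\Psi=\tilde a+\tilde\kappa G_{\tilde\omega}$, where $\omega,\tilde\omega$ are left-infinite and $|\kappa|,|\tilde\kappa|\in[1/C,1]$. Suppose that $|\Psi-\tilde\Psi|\le2^{-Rk}$ on an interval $J\subseteq[0,1]$ of length at least $2^{-k}$. Then $\omega$ and $\tilde\omega$ have a common suffix of length at least $Ck$.
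\end{lemma}

\begin{proof}
Consider the triples $(\omega,\tilde\omega,y)$ with $y\in[0,1]$ and with $\omega,\tilde\omega$ left-infinite words whose last letters differ. They form a compact set. For each triple, some derivative of the nonzero analytic function $N_\omega-N_{\tilde\omega}$ does not vanish at $y$, and this is an open condition. Hence there is $D$ such that, for every triple, one of the derivatives of order $0,\dots,D$ is bounded away from zero. Taylor's theorem then gives $c_1>0$ such that
$$
\sup_{J'}|N_\omega-N_{\tilde\omega}|\ge c_1|J'|^D
$$
for all such words and all intervals $J'\subseteq[0,1]$.

Now suppose that the longest common suffix $v$ of the words in the statement has length less than $Ck$. Apply \eqref{chain} and the last estimate with $J'=g_v(J)$. This gives $\sup_J|N_\omega-N_{\tilde\omega}|\ge2^{-C'k}$, where $C'$ does not depend on $R$.

On the other hand, the second and third derivatives of $\Psi-\tilde\Psi$ are bounded. For $R>3$, finite differences with step $2^{-Rk/3}$ show that its first two derivatives are $O(2^{-Rk/3})$ on $J$. Since $N_\omega=\Psi''/\Psi'$ and $|\Psi'|\asymp1$, and likewise for $\tilde\Psi$, we get $|N_\omega-N_{\tilde\omega}|=O(2^{-Rk/3})$ on $J$. This is a contradiction if $R>3C'+3$.
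\end{proof}

\subsection{Approximate squares and the number $\alpha$}

Fix $c\in(0,1)$ with $c\le|f_i'|$ and $c\le|d(\omega,j)|$ for all letters $i,j$ and all $\omega\in\mathcal W$. Implicit constants may depend on $c$. Let $\cF$ be the compact set of triples $F=(\lambda,\kappa,\omega)$ with $\lambda,\kappa\in\R$, $c\le|\lambda|,|\kappa|\le1$ and $\omega\in\mathcal W$. We also regard $F$ as the projection
$$
F(x,y)=\lambda x+\kappa G_\omega(y).
$$

Pairs of finite words $B=(u,v)$ are concatenated coordinatewise, and we put $\phi_B(x,y)=(f_u(x),g_v(y))$. By \eqref{geom}, for every $k\ge0$,
\begin{equation}\label{renorm}
F\circ\phi_B=F(\phi_B(0))+2^{-k}F_{B,k},\qquad
F_{B,k}:=\big(2^k\lambda f_u',\,2^k\kappa d(\omega,v),\,\omega v\big).
\end{equation}
We say that $B$ has \textit{level} $k$ if $F_{B,k}\in\cF$ for some $F\in\cF$. In that case both sides of $\phi_B([0,1]^2)$ are comparable to $2^{-k}$, and we call this rectangle an \textit{approximate square}. By (S2) there are $O(2^{sk})$ pairs of level $k$. Let $\Xi$ be the finite set of pairs of level $1$.

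A pair $\xi=(u,v)$ is a \textit{child} of $F$ if
$$
|2\lambda f_u'|\le1,\qquad|2\kappa d(\omega,v)|\le1,
$$
and no proper prefix of $u$ or $v$ satisfies the respective inequality. Empty words are allowed. The choice of $c$ ensures that $F_{\xi,1}\in\cF$. So the children are the edges of a directed graph with vertex set $\cF$. The concatenation $B=\xi_1\cdots\xi_k$ along a path from $F$ is a \textit{$k$-th descendant} of $F$. Given $F$ and $k$, it determines its factors. The sets $\phi_B(X\times Y)$, with $B$ a $k$-th descendant of $F$, cover $X\times Y$.

For $F\in\cF$ and $z\in\R$, put $S_k(F,z)=\{P\in X\times Y:|F(P)-z|\le2^{-k}\}$, and define
$$
\alpha_k=\max_{F\in\cF}\max_{z\in\R}\mathcal N_k\big(S_k(F,z)\big).
$$
Every approximate square meets $X\times Y$. Hence (S1) gives, for every fixed $C$,
\begin{equation}\label{count}
\#\big\{B\text{ of level }k:|F(\phi_B(0))-z|\le C2^{-k}\big\}=O(\alpha_k).
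\end{equation}

\begin{lemma}\label{sub}
There is $C_1$ such that for all $k,m\ge1$, all $F\in\cF$ and $z\in\R$, and every dyadic square $Q$ of level $k$,
\begin{equation}\label{local}
\mathcal N_{k+m}\big(Q\cap S_{k+m}(F,z)\big)\le C_1\alpha_m.
\end{equation}
In particular, the limit $\alpha:=\lim_{k\to\infty}\alpha_k^{1/k}$ exists.
\end{lemma}

\begin{proof}
By (S1), $Q$ meets $\phi_B(X\times Y)$ for $O(1)$ of the $k$-th descendants $B$ of $F$. By \eqref{renorm}, the part of $S_{k+m}(F,z)$ in $\phi_B(X\times Y)$ is $\phi_B(S_m(F_{B,k},z'))$ for some $z'$. This proves \eqref{local}. Summing over $Q$ gives $\alpha_{k+m}\le C_1\alpha_k\alpha_m$, so the limit exists.
\end{proof}

Write $\gamma=\log\alpha$. Our aim is to prove that $\gamma\le\max\{0,s-1\}$.

\section{A stationary process of maximal fibre entropy}\label{sec3}

We first realize $\gamma$ as a conditional entropy.

\begin{lemma}\label{process}
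There are $C_0$ and a stationary process $(\xi_t,F_t,z_t)_{t\in\mathbb Z}$ with values in $\Xi\times\cF\times[-C_0,C_0]$ such that
\begin{equation}\label{rel}
F_t=(F_{t-1})_{\xi_t,1},\qquad z_{t-1}=F_{t-1}(\phi_{\xi_t}(0))+z_t/2.
\end{equation}
Moreover, with $B_k=\xi_1\cdots\xi_k$ and $\cP_t=\sigma(\xi_i,F_i:i\le t)$,
\begin{equation}\label{fibre}
H(B_k|\cP_0,z_0)\ge\gamma k\qquad\text{for all }k\ge1.
\end{equation}
\end{lemma}

\begin{proof}
Fix $n$ and choose $F,z$ attaining $\alpha_n$. Pick $\alpha_n$ points of $S_n(F,z)$ in distinct dyadic squares of level $n$. For each point, pick an $n$-th descendant $\xi_1\cdots\xi_n$ of $F$ whose approximate square contains it. Now choose one of the points uniformly at random, and put $e_t=H(\xi_1,\dots,\xi_t)$. An approximate square of level $n$ contains $O(1)$ of the points, so $e_n\ge\gamma n-o(n)$. For $0\le t\le n$, put
$$
F_t=F_{\xi_1\cdots\xi_t,t},\qquad z_t=2^t\big(z-F(\phi_{\xi_1\cdots\xi_t}(0))\big).
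$$
The numbers $z_t$ are uniformly bounded, and \eqref{rel} holds for $1\le t\le n$ by \eqref{renorm}. Since a descendant determines its factors,
$$
H(\xi_{t+1}\cdots\xi_{t+k}|\xi_1,\dots,\xi_t)=e_{t+k}-e_t.
$$
The increments of $e_t$ are bounded. Hence, for fixed $k$, the average of this quantity over $0\le t\le n-k$ is at least $\gamma k-o(1)$.

Extend the sequence to all $t\in\mathbb Z$ by a fixed symbol, and shift it by an independent time $t$ which is uniform in $\{0,\dots,n-1\}$. For the shifted sequence, the variable $W=((\xi_i,F_i)_{i\le0},z_0)$ is a function of $t$ and the original $\xi_1,\dots,\xi_t$. So the shifted sequence satisfies $H(B_k|W)\ge\gamma k-o(1)$.

Take a weak limit along a subsequence of $n$. It is stationary, and it satisfies the closed conditions \eqref{rel}. For the limit law, $H(B_k|W)$ is the infimum of the entropies conditioned on finite partitions of the range of $W$ with null boundaries. Each of these entropies passes to the limit, which gives \eqref{fibre}.
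\end{proof}

Fix this process, and write $F_t=(\lambda_t,\kappa_t,\omega_t)$ and $B_k=(u_k,v_k)$. Note that the numbers $z_t$ are not among the generators of $\cP_t$. By \eqref{rel}, $\cP_k$ is generated by $\cP_0$ and $\xi_1,\dots,\xi_k$, the pair $B_k$ has level $k$, and
\begin{equation}\label{offset}
z_0=F_0(\phi_{B_k}(0))+2^{-k}z_k.
\end{equation}
The length of $v_k$ tends to infinity with $k$. It follows that $\omega_t$ is the left-infinite concatenation of the second coordinates of the pairs $\xi_i$, $i\le t$.

\begin{lemma}\label{spread}
We have $H(v_k|\cP_0,z_0)\ge\gamma k-O(1)$. If $\gamma>0$, then
$$
\lim_{k\to\infty}\EE\max_v\PP(v_k=v|\cP_0)=0.
$$
\end{lemma}

\begin{proof}
By \eqref{offset} and (S1), $u_k$ takes $O(1)$ values given $F_0,z_0,v_k$. So the first claim follows from \eqref{fibre}.

By \eqref{count}, $v_k$ takes $O(\alpha_k)$ values given $F_0,z_0$. Put $p=\max_v\PP(v_k=v|\cP_0,z_0)$. Then
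$$
\gamma k-O(1)\le H(v_k|\cP_0,z_0)\le1+(1-\EE p)(\gamma k+o(k)).
$$
Thus $\EE p\to0$. Removing $z_0$ from the conditioning cannot increase $\EE p$.
\end{proof}

The next lemma provides the approximate independence of consecutive blocks.

\begin{lemma}\label{indep}
Uniformly in $k$, as $m\to\infty$,
$$
I(\xi_1,\dots,\xi_k;\xi_{k+1},\dots,\xi_{k+m}|\cP_0)=o(m).
$$
\end{lemma}

\begin{proof}
Let $\mathfrak h$ be the entropy rate of $(\xi_t)$, and write $\xi_{\le t}=(\xi_i)_{i\le t}$. By stationarity, the mutual information is at most
$$
H(\xi_1,\dots,\xi_m)-H(\xi_1,\dots,\xi_m|\cP_0).
$$
So it suffices to show that $H(\xi_1,\dots,\xi_m|\cP_0)\ge m\mathfrak h-2$.

The word $\omega_t$ and the ratios $\lambda_t/\lambda_{t-1}$ and $\kappa_t/\kappa_{t-1}$ are functions of $\xi_{\le t}$. Let $\theta_t^j$ consist of the signs of $\lambda_t,\kappa_t$ and the numbers $[\log|\lambda_t|]_j$, $[\log|\kappa_t|]_j$. Then $\sigma(\xi_{\le0},\theta_0^j)$ increases to $\cP_0$ as $j\to\infty$. For $t\ge0$, the variable $\theta_t^j$ takes at most four values given $\xi_{\le t}$ and $\theta_0^j$. Splitting into $n$ blocks of length $m$, and using (E1) and stationarity, we get
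\begin{align*}
nm\mathfrak h-H(\theta_0^j)&\le H(\xi_1,\dots,\xi_{nm}|\xi_{\le0},\theta_0^j)\\
&\le n\big(H(\xi_1,\dots,\xi_m|\xi_{\le0},\theta_0^j)+2\big).
\end{align*}
Divide by $n$, let $n\to\infty$, and then let $j\to\infty$.
\end{proof}

We now turn to the projection $z_0$. Put $a_m=H([z_0]_m|\cP_0)$.

\begin{lemma}\label{proj}
Uniformly in $k,m\ge0$,
\begin{equation}\label{am}
H([z_0]_{k+m}|\cP_k)=a_m+O(1).
\end{equation}
Moreover, $a_m/m$ converges to a finite limit $\sigma$.
\end{lemma}

\begin{proof}
The first term on the right of \eqref{offset} is $\cP_k$-measurable, so \eqref{am} follows from stationarity. For the same reason, $[z_0]_k$ takes $O(1)$ values given $\cP_k$. Hence
\begin{equation}\label{Delta}
\begin{aligned}
\Delta(k,m)&:=I\big(\xi_1,\dots,\xi_k;[z_0]_{k+m}\big|\cP_0,[z_0]_k\big)\\
&\phantom{:}=a_{k+m}-a_k-a_m+O(1).
\end{aligned}
\end{equation}
As $\Delta(k,m)\ge0$, the sequence $a_m$ is superadditive up to a constant. Also $a_m\le m+O(1)$, so $a_m/m$ has a finite limit.
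\end{proof}

Call $E\subseteq\R$ \textit{$(\beta,q)$-thin at level $t$} if it is a union of dyadic intervals of level $t+q$, at most $2^{\beta q}$ of which lie in any one dyadic interval of level $t$.

\begin{lemma}\label{thin}
Let $\beta>s-\gamma$. There are $\cP_0$-measurable sets $E_{t,q}$, each $(\beta,q)$-thin at level $t$, such that
$$
\lim_{q\to\infty}\limsup_{n\to\infty}\frac1n\sum_{t=0}^{n-1}\PP(z_0\notin E_{t,q})=0.
$$
\end{lemma}

\begin{proof}
Put $\epsilon=(\beta-s+\gamma)/3$. For a dyadic interval $J$ of level $q$, let $r(J)$ be the number of pairs $B$ of level $q$ such that $F_0(\phi_B(0))$ is within $C_02^{-q}$ of $J$. Then $\sum_Jr(J)=O(2^{sq})$, and $\log r(J)\le\gamma q+o(q)$ by \eqref{count}.

Let $J_0$ be the interval containing $z_0$. By \eqref{offset}, $B_q$ is one of the pairs counted by $r(J_0)$. So $\EE\log r(J_0)\ge\gamma q$ by \eqref{fibre}. Markov's inequality now shows that $r(J_0)\ge2^{(\gamma-\epsilon)q}$ with probability $1-o(1)$ as $q\to\infty$. Only $O(2^{(\beta-2\epsilon)q})$ intervals $J$ satisfy this inequality. By stationarity and \eqref{offset}, it follows that $[z_0]_{t+q}$ lies in a $\cP_t$-measurable set of size $O(2^{(\beta-2\epsilon)q})$ with probability $1-o(1)$, uniformly in $t$.

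Let $p$ and $p'$ be the conditional probabilities of the observed value of $[z_0]_{t+q}$, given $(\cP_0,[z_0]_t)$ and $(\cP_t,[z_0]_t)$ respectively. The previous paragraph gives
$$
\PP\big(p'<2^{-(\beta-\epsilon)q}\big)\le o(1)+O(2^{-\epsilon q}).
$$
We have $\EE\log(p'/p)=\Delta(t,q)$ and $\EE\log^+(p/p')\le\EE(p/p')\le1$. Hence $\EE\log^+(p'/p)\le\Delta(t,q)+1$.

Let $E_{t,q}$ be the union of those intervals of level $t+q$ whose conditional probability, given $\cP_0$ and the interval of level $t$ containing them, is at least $2^{-\beta q}$. This set is $(\beta,q)$-thin at level $t$, and
$$
\PP(z_0\notin E_{t,q})=\PP(p<2^{-\beta q})\le o(1)+\frac{\Delta(t,q)+1}{\epsilon q}.
$$
By \eqref{Delta}, the upper limit of the averages of $\Delta(t,q)$ over $t<n$ is $\sigma q-a_q+O(1)=o(q)$. The lemma follows.
\end{proof}

\section{Sums of weakly dependent variables}\label{sec4}

This section does not use the process. We show that if $U$ has positive entropy per scale, and carries little information about $W$ and about $U+W$, then $U+W$ cannot be thin at most scales.

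\begin{lemma}\label{sum}
Let $\rho>0$, $C\ge1$ and $\beta<1$. Suppose that for each large $\ell$ we are given bounded real random variables $U,W,Z$ and a $\sigma$-algebra $\cA$ such that
\begin{gather}
|U|\le C,\qquad|Z-U-W|\le C2^{-\ell},\label{h1}\\
H([U]_\ell|\cA)\ge\rho\ell,\label{h2}\\
I([U]_\ell;[W]_\ell|\cA)+I([U]_\ell;[Z]_\ell|\cA)=o(\ell).\label{h3}
\end{gather}
Fix $q$ sufficiently large in terms of $\rho$ and $\beta$. For $0\le t<\ell$, let $E_t$ be an $\cA$-measurable set which is $(\beta,q)$-thin at level $t$. Then, as $\ell\to\infty$,
$$
\sum_{t=0}^{\ell-1}\PP(Z\notin E_t)\ge\big(\rho/4-o(1)\big)\ell.
$$
\end{lemma}

\begin{proof}
Put $L=\lceil10/\rho\rceil$. Take $q$ so large that $(2^L+5)2^{(\beta-1)q}\le1/4$, and put $\delta=2^{-q-4}$. In this proof $t$ ranges over the integers with $q\le t\le\ell-L-\log(C+1)$. Write
$$
\cG_t=\cA\vee\sigma([U]_t),\qquad V_t=[U]_{t+L},\qquad\tau=2^{-t-L}.
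$$
By \eqref{h1},
\begin{equation}\label{near}
\big|[Z]_\ell-[W]_\ell-V_t\big|\le2\tau.
\end{equation}

\vspace{0.2cm}
\textit{Step (i): passing to single scales.}
\vspace{0.2cm}

Let $V_t'$ be a conditionally independent copy of $V_t$ given $\cG_t$, and put $p_t=\PP(|V_t-V_t'|\ge8\tau)$. Given $\cG_t$, the variable $V_t$ takes at most $2^L$ values, all in $\tau\mathbb Z$. Hence
$$
H(V_t|\cG_t)=H(V_t|\cG_t,V_t')\le1+\log15+Lp_t.
$$
By \eqref{h2} and the chain rule, $\sum_tH(V_t|\cG_t)\ge L\rho\ell-O(1)$. Therefore
\begin{equation}\label{pt}
\sum_tp_t\ge\rho\ell/2-O(1).
\end{equation}
Put $\iota_t=I(V_t;[W]_\ell|\cG_t)+I(V_t;[Z]_\ell|\cG_t)$. Expand these quantities by the chain rule, one binary digit of $U$ at a time. Each digit occurs for at most $L$ values of $t$, so \eqref{h3} gives
\begin{equation}\label{iota}
\sum_t\iota_t=o(\ell).
\end{equation}

\vspace{0.2cm}
\textit{Step (ii): approximate translation invariance.}
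\vspace{0.2cm}

Condition on $\cG_t$, and let $\mu,\nu$ be the conditional laws of $[W]_\ell,[Z]_\ell$. Call a value $a$ of $V_t$ \textit{good} if further conditioning on $V_t=a$ changes each of $\mu,\nu$ by at most $\delta$ in total variation. By the inequalities of Pinsker and Markov, the overall probability that $V_t$ is not good is at most $\iota_t/\delta^2$. So, on a $\cG_t$-measurable event of probability at least $p_t-2\iota_t/\delta^2$, there are good values $a,a'$ with $a'-a\ge8\tau$. We claim that on this event
\begin{equation}\label{half}
\nu(E_{t+L-q})\le1/2.
\end{equation}

By \eqref{near}, there is a coupling of $\mu$ and $\nu$ in which the second variable minus the first is within $2\tau$ of $a$, except with probability $2\delta$. The same holds for $a'$. Gluing these couplings along $\mu$ gives a coupling $(Z_1,Z_2)$ of $\nu$ with itself such that
$$
4\tau\le Z_2-Z_1\le(2^L+4)\tau
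$$
except with probability $4\delta$. Extend it to a stationary Markov chain $Z_1,\dots,Z_{2^q}$.

Except with probability $4\delta2^q=1/4$, these $2^q$ points lie in distinct dyadic intervals of level $t+L$, and in at most $2^L+5$ dyadic intervals of level $t+L-q$. In that case at most $(2^L+5)2^{\beta q}\le2^q/4$ of them belong to $E_{t+L-q}$. Each point has law $\nu$, so taking expectations gives \eqref{half}.

The set $E_{t+L-q}$ is a union of intervals of level $t+L\le\ell$, so it contains $Z$ if and only if it contains $[Z]_\ell$. Thus
$$
\PP(Z\notin E_{t+L-q})\ge p_t/2-\iota_t/\delta^2.
$$
Sum over $t$, and use \eqref{pt} and \eqref{iota}.
\end{proof}

\section{Dimension of intersections}\label{sec5}

We return to the process of Section \ref{sec3}. The next lemma finds a range of scales in which $z_0$ is a sum of the kind treated in Lemma \ref{sum}.

\begin{lemma}\label{linear}
Suppose that $\gamma>0$. There are $\rho>0$ and $C\ge1$ with the following property. For each large $\ell$ there are an integer $0\le n\le C\ell$, random variables $U,W$ and a $\sigma$-algebra $\cA\supseteq\cP_0$ such that \eqref{h1}, \eqref{h2} and \eqref{h3} hold with $Z=2^nz_0$.
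\end{lemma}

\begin{proof}
Choose $C_2\ge1/c$ such that $v_k$ has length at most $C_2k$ for all $k\ge1$. Let $R$ be given by Lemma \ref{past} for the constant $C_2$. Put
$$
K=\lceil6/\gamma\rceil,\qquad M=(R+1)K,\qquad k=K\ell.
$$
Implicit constants may now depend on $K$ and $M$. Let $S=(\xi_1,\dots,\xi_k)$ and $T=(\xi_{k+1},\dots,\xi_{k+M\ell})$. By Lemma \ref{indep},
\begin{equation}\label{ST}
I(S;T|\cP_0)=o(\ell).
\end{equation}

Put $(x,y)=\phi_{\xi_{k+1}\cdots\xi_{k+M\ell}}(0)$. Let $[y',y'+2^{-\ell}]\subseteq[0,1]$ be the leftmost closed dyadic interval of level $\ell$ containing $y$, and write $y=y'+2^{-\ell}w$. Then $x,y',w$ are functions of $T$. The function
$$
\Psi=2^kF_0(\phi_{B_k}(0))+\kappa_kG_{\omega_k}
$$
is determined by $\cP_0$ and $S$. Let $\Theta$ be the Taylor polynomial of degree $M$ at $0$ of $\zeta\mapsto\Psi(y'+2^{-\ell}\zeta)$. It approximates this function on $[0,1]$ with error $O(2^{-M\ell})$. Applying \eqref{offset} to $z_0$ and then to $z_k$ gives
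\begin{equation}\label{taylor}
2^kz_0=\lambda_kx+\Theta(w)+O(2^{-M\ell}).
\end{equation}
Identify polynomials with their coefficient vectors, and put
$$
\Theta_j=[\Theta]_{j\ell},\qquad\cC=\cP_0\vee\sigma(\lambda_k,y').
$$

\vspace{0.2cm}
\textit{Step (i): choosing the scales.}
\vspace{0.2cm}

Two outcomes with the same $y'$ and $\Theta_M$ have functions $\Psi$ within $O(2^{-(R+1)k})$ of each other on $[y',y'+2^{-\ell}]$. The word $v_k$ is a suffix of $\omega_k$. So, by Lemma \ref{past}, $v_k$ takes $O(k)$ values given $y'$ and $\Theta_M$.

Next we count the values of $(\lambda_k,y',\Theta_2)$ given $\cP_0$ and $z_0$. The number $\lambda_k=2^k\lambda_0f_{u_k}'$ depends only on how often each letter occurs in $u_k$, so it takes $k^{O(1)}$ values. The point $y'$ takes at most $2^\ell$ values. The constant coefficient of $\Theta$ is $2^kz_0+O(1)$, and for $i\ge1$ the $i$-th coefficient is $O(2^{-i\ell})$. Hence $\Theta_2$ takes $O(2^{3\ell})$ values. By Lemma \ref{spread} and (E1),
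$$
H(\Theta_M|\cC,\Theta_2)\ge H(v_k|\cC,\Theta_2)-O(\log\ell)\ge\gamma k-4\ell-O(\log\ell)\ge\ell.
$$
By the chain rule, there is $j\in\{2,\dots,M-1\}$ with
\begin{equation}\label{window}
H(\Theta_{j+1}|\cC,\Theta_j)\ge\ell/M.
\end{equation}

Put $n=k+j\ell$ and $Z=2^nz_0$, and define
\begin{gather*}
U=2^{j\ell}(\Theta-\Theta_j)([w]_\ell),\qquad W=2^{j\ell}\big(\lambda_kx+\Theta_j(w)\big),\\
\cA'=\cC\vee\sigma(\Theta_j,[w]_\ell),\qquad\cA=\cA'\vee\sigma([W]_0).
\end{gather*}
The polynomial $2^{j\ell}(\Theta-\Theta_j)$ has coefficients in $[0,1)$. So \eqref{h1} follows from \eqref{taylor}.

\vspace{0.2cm}
\textit{Step (ii): proof of \eqref{h3}.}
\vspace{0.2cm}

We obtain $\cA$ from $\cP_0$ by adjoining first $(y',[w]_\ell)$, then $(\lambda_k,\Theta_j)$, and then $[W]_0$. Given what precedes them, these are functions of $T$, $S$ and $T$ respectively. By (E2) and \eqref{ST},
$$
I(S;T|\cA)\le I(S;T|\cA')=o(\ell).
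$$
Given $\cA'$, the variable $U$ is a function of $S$ and $W$ is a function of $T$. Hence $I([U]_\ell;[W]_\ell|\cA)=o(\ell)$, and also
\begin{equation}\label{drop}
H([U]_\ell|\cA)\ge H([U]_\ell|\cA')-o(\ell).
\end{equation}

Since $Z-W=O(1)$, the variable $[z_0]_n$ takes $O(1)$ values given $\cA$. Thus
$$
H([Z]_\ell|\cA)\le a_{n+\ell}-a_n+O(1).
$$
On the other hand, $\cA$ and $U$ are determined by $\cP_n$ and the triple $(y',[w]_\ell,[W]_0)$. Now $\cP_n$ determines $Z$ up to $O(1)$, and it determines $y$ up to $O(2^{-2\ell})$ because $j\ge2$. So the triple takes $O(1)$ values given $\cP_n$. By (E1) and \eqref{am},
$$
H([Z]_\ell|\cA,[U]_\ell)\ge a_\ell-O(1).
$$
Therefore $I([U]_\ell;[Z]_\ell|\cA)\le a_{n+\ell}-a_n-a_\ell+O(1)$. This is $o(\ell)$ by Lemma \ref{proj}, since $n\le(K+M)\ell$.

\vspace{0.2cm}
\textit{Step (iii): proof of \eqref{h2}.}
\vspace{0.2cm}

Let $w_0,\dots,w_M$ be conditionally independent copies of $[w]_\ell$ given $\cP_k$ and $y'$. Put $U_i=2^{j\ell}(\Theta-\Theta_j)(w_i)$ and $p=\lfloor\sqrt\ell\rfloor$.

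We first check that the points $w_i$ are $2^{-p}$-separated with probability $1-o(1)$. Let $\tilde v$ be the second coordinate of $\xi_{k+\ell+1}\cdots\xi_{k+\ell+p}$, and let $J$ range over the intervals of length $2^{2-\ell-p}$. Given $\cP_{k+\ell}$, the event $y\in J$ leaves $O(1)$ possibilities for $\tilde v$ by (S1), and $y'$ takes $O(1)$ values. Hence
\begin{align*}
\PP(|w_0-w_1|<2^{-p})&\le\EE\sup_J\PP(y\in J|\cP_k,y')\le\EE\sup_J\PP(y\in J|\cP_{k+\ell},y')\\
&\le O(1)\cdot\EE\max_v\PP(\tilde v=v|\cP_{k+\ell}).
\end{align*}
This tends to zero by Lemma \ref{spread} and stationarity.

Suppose that the $w_i$ are $2^{-p}$-separated. By Lagrange interpolation, the pairs $(w_i,[U_i]_\ell)$ then determine the coefficients of $2^{j\ell}(\Theta-\Theta_j)$ up to $O(2^{Mp-\ell})$. Given $\Theta_j$, this leaves $2^{O(p)}$ possibilities for $\Theta_{j+1}$. Without the separation there are at most $2^{(M+1)\ell}$ possibilities. Writing $\mathbf w=(w_0,\dots,w_M)$, we obtain
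\begin{align*}
H(\Theta_{j+1}|\cC,\Theta_j,\mathbf w)&\le\sum_{i=0}^MH([U_i]_\ell|\cC,\Theta_j,w_i)+o(\ell)\\
&=(M+1)H([U]_\ell|\cA')+o(\ell).
\end{align*}
Conditioning on $\mathbf w$ costs little. Indeed, (E2), (E3) and \eqref{ST} give
\begin{align*}
I(\Theta_{j+1};\mathbf w|\cC,\Theta_j)&\le I(S;\mathbf w|\cP_0,y')\\
&\le(M+1)\,I(S;[w]_\ell|\cP_0,y')=o(\ell).
\end{align*}
Combining the last two estimates with \eqref{window} and \eqref{drop}, we get
$$
H([U]_\ell|\cA)\ge\frac{\ell}{M(M+1)}-o(\ell).
$$
So \eqref{h2} holds with $\rho=1/(2M(M+1))$.
\end{proof}

\begin{proposition}\label{main}
We have $\gamma\le\max\{0,s-1\}$.
\end{proposition}

\begin{proof}
Suppose not. Then $\gamma>0$, and we can choose $\beta$ with $s-\gamma<\beta<1$. Let $E_{t,q}$ be the sets of Lemma \ref{thin}, and let $\rho,C,n,\cA$ be as in Lemma \ref{linear}. The sets $2^nE_{n+t,q}$ are $\cA$-measurable and $(\beta,q)$-thin at level $t$. By Lemma \ref{sum}, for every large $q$,
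$$
\sum_{t=n}^{n+\ell-1}\PP(z_0\notin E_{t,q})\ge\big(\rho/4-o(1)\big)\ell\qquad\text{as }\ell\to\infty.
$$
Since $n\le C\ell$, the upper limit in Lemma \ref{thin} is at least $\rho/(4C+4)$ for every large $q$. This contradicts that lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Choose $D\ge1$ with $1/D\le|h'|\le D$ on $[0,1]$, and take $c\le D^{-2}$ in the definition of $\cF$. The set $X\cap h(Y)$ is bi-Lipschitz equivalent to
$$
\Gamma=\{(x,y)\in X\times Y:x=h(y)\}.
$$
Fix $m$. Let $Q$ be a dyadic square of level $k$ containing a point $P=(x_0,y_0)$ of $\Gamma$. The projection $F(x,y)=(x-h'(y_0)y)/D$ belongs to $\cF$. Since $h'$ is uniformly continuous on $[0,1]$, we have $Q\cap\Gamma\subseteq S_{k+m}(F,F(P))$ whenever $k$ is large in terms of $m$ and $h$. By \eqref{local},
$$
\mathcal N_{k+m}(Q\cap\Gamma)\le C_1\alpha_m.
$$
Iterating this estimate gives $\dim_A\Gamma\le\frac1m\log(C_1\alpha_m)$. Let $m\to\infty$ and apply Proposition \ref{main}.
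\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We may assume that both sets are nonempty. Let $X_n$ be the attractor of the maps $x\mapsto(x+i)/b^n$, over those $i$ for which $[ib^{-n},(i+1)b^{-n})$ meets $A_1$. This is a linear regular system, and $A_1\subseteq X_n$. The box and Hausdorff dimensions of $A_1$ agree by \cite{Fu67}, so $\dim_HX_n\to\dim_HA_1$.

Put $g_j(y)=1/(j+y)$ for integers $j\ge1$. For $v=j_1\cdots j_n$, the formula for $g_v$ in terms of convergents gives
$$
N_v(y)=-\frac{2r}{1+ry},\qquad r=[0;j_n,\dots,j_1].
$$
So, for $\omega=\cdots j_{-1}j_0$, the function $N_\omega$ determines the number $[0;j_0,j_{-1},\dots]$, and hence determines $\omega$.

The partial quotients of points of $A_2$ are uniformly bounded, because $A_2$ is invariant and bounded away from $0$. Let $\Lambda_n$ be the finite set of their initial words of length $n\ge2$. By the previous paragraph, $\{g_v\}_{v\in\Lambda_n}$ is a strongly nonlinear regular system. Its attractor $Y_n$ contains $A_2$.

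Let $t>\dim_HA_2$. The dimension of an ergodic measure on $A_2$ is its entropy divided by its Lyapunov exponent. By the variational principle, the pressure of $-t\log|T_G'|$ on $A_2$ is therefore negative. Thus $\sum_{v\in\Lambda_n}\sup|g_v'|^t<1$ for large $n$, which gives $\dim_HY_n\le t$. Hence $\dim_HY_n\to\dim_HA_2$. Apply Theorem \ref{th1} to $X_n$ and $Y_n$, and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Fix $\epsilon>0$, and let $x$ belong to the set in question. Its two orbit closures satisfy the hypotheses of Theorem \ref{th2}. By the preceding proof, $x\in X_n\cap Y_n$ for a pair of attractors with $\dim_HX_n+\dim_HY_n<1+t+\epsilon$. Each such pair is specified by finitely many integers, so only countably many pairs occur. By Theorem \ref{th1}, each of the intersections has packing dimension at most $t+\epsilon$. Packing dimension is countably stable and $\epsilon$ is arbitrary, so the corollary follows.
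\end{proof}

\end{document}
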